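\documentclass[11pt]{article}
\usepackage{amsmath, amssymb, amsthm}
\usepackage[margin=25mm]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PSL}{PSL_2(\C)}
\newcommand{\PGL}{PGL_n(\C)}
\newcommand{\sln}{\mathfrak{sl}_n}
\newcommand{\Ei}{\mathfrak{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\br}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}

\begin{document}
\title{A Torelli theorem for eigenvalue varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $M$ be an oriented, cusped hyperbolic 3--manifold of finite volume. For each $n$, the $\PGL$--characters near the complete structure restrict on the boundary to a branch of an eigenvalue variety. We show that these branches, for any infinite set of ranks $n$, determine the volume and the commensurability class of $M$. Hence they determine $M$ up to finitely many possibilities, and they are a complete invariant of hyperbolic knots without hidden symmetries. The main step is to recover sums over pairs and triples of horoballs from the first two derivatives of the branches.
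\end{abstract}

\section{Introduction}

Let $M=\Gamma\backslash\HH^3$ be an oriented, complete hyperbolic 3--manifold of finite volume with $h\ge 1$ cusps. Dunfield \cite{du} for one cusp, and Klaff and Tillmann \cite{kt} in general, proved that restriction to the boundary is birational onto its image on a Dehn surgery component of the $\PSL$--character variety. So this component can be recovered from the eigenvalue variety \cite{ti2}, which for $h=1$ is the curve of the $A$--polynomial \cite{ccgls}. Can the manifold be recovered as well?

In rank two it cannot. Mutation can change a knot without changing the geometric factor of its $A$--polynomial \cite{cl,ti1}. Filling one of two strongly isolated cusps, as in Neumann and Reid \cite{nr}, even gives infinitely many manifolds with the same geometric factor and distinct volumes. This paper shows that the missing information is present on the boundary in higher rank.

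Number the cusps and choose a basis $(\mu_j,\lambda_j)$ of each peripheral subgroup; we then call $M$ \emph{marked}. Let $\rho_n$ be the composition of the holonomy with the irreducible representation $\iota\colon\PSL\to\PGL$. For $\rho$ near $\rho_n$, write $\rho(\mu_j)=\exp A_j$ and $\rho(\lambda_j)=\exp B_j$, where $A_j,B_j\in\sln$ are close to the nilpotent logarithms at $\rho_n$. List the eigenvalues of $A_j$ and $B_j$ in the order given by a common invariant flag. The points obtained in this way form a germ
$$\Ei_n(M)\subset \C^{2nh}$$
at the origin. It is the geometric branch, in logarithmic coordinates, of the rank $n$ eigenvalue variety (compare \cite{gu,zi}). For $n=2$ it is the germ studied by Neumann and Zagier \cite{nz}.

\begin{thm}\label{thm:main}
Let $M=\Gamma\backslash\HH^3$ and $M'=\Gamma'\backslash\HH^3$ be marked, oriented hyperbolic 3--manifolds of finite volume with $h\ge1$ cusps. If $\Ei_n(M)=\Ei_n(M')$ for infinitely many $n$, then $M$ and $M'$ are commensurable and have the same volume.

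More precisely, for each $j$ some $\phi_j\in\PSL$ conjugates $\Gamma'$ to a group commensurable with $\Gamma$, and conjugates $(\mu'_j,\lambda'_j)$ to $(\mu_j,\lambda_j)$ or $(\mu_j^{-1},\lambda_j^{-1})$.
\end{thm}

Recall that $M$ has \emph{no hidden symmetries} if the commensurator of $\Gamma$ equals its normaliser. We mark a knot complement by a meridian and a longitude.

\begin{cor}\label{cor:main}
Given $M$, only finitely many manifolds $M'$ have a marking with $\Ei_n(M')=\Ei_n(M)$ for infinitely many $n$. If $M$ and $M'$ are the complements of hyperbolic knots $K$ and $K'$ in $S^3$, and $M$ has no hidden symmetries, then this condition implies that $K$ and $K'$ are isotopic as unoriented knots.
\end{cor}

Knots with hidden symmetries exist, but there are none apart from the figure eight knot among the hyperbolic two-bridge knots \cite{rw} or the hyperbolic knots with at most twelve crossings \cite{ghh}. For example, the Conway and Kinoshita--Terasaka knots are distinguished by $\Ei_n$ for all sufficiently large $n$. For knots with hidden symmetries, we obtain only the conclusion of Theorem~\ref{thm:main} and finite ambiguity. For general manifolds, commensurability is the natural conclusion: if $M$ and $M'$ cover a manifold with $h$ cusps and their markings have the same images, then they have the same germs in every rank, by Theorem~\ref{thm:mp} below.

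The proof runs as follows. The tangent vectors to the character variety at $\rho_n$ are, apart from those in rank two, represented by convergent Eisenstein series (\S\ref{sec:forms}). Their boundary values are sums over pairs of horoballs, and their triple products are sums over triples of horoballs. If $\Ei_n(M)=\Ei_n(M')$, then all deformations are unobstructed on the closed manifold obtained by gluing $M$ to $M'$, and this forces the sums for $M$ and $M'$ to agree (\S\ref{sec:gluing}). As $n$ grows, the sums recover enough of the horoball packing for Ratner's theorem to apply (\S\ref{sec:packings}). The argument is assembled in \S\ref{sec:proofs}.

The closest earlier result known to us is due to Menal-Ferrer and Porti \cite{mp3}, who recover the volume and the complex length spectrum from the Reidemeister torsions of the same sequence of representations. Those invariants are not boundary data. The use of Eisenstein forms and their constant terms follows Harder \cite{ha}, and the idea of recovering a manifold from orthogeodesic data appears in Meyerhoff \cite{me}.

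\section{Dehn surgery components in higher rank}
\label{sec:rank}

This section fixes notation and recalls the local structure of the character variety at $\rho_n$.

For $\alpha,\beta\in\C^2$, let $\br{\alpha}{\beta}=\alpha_1\beta_2-\alpha_2\beta_1$, and let $N_\alpha\in\mathfrak{sl}_2$ be the map $x\mapsto\br{\alpha}{x}\alpha$. The $\PSL$--module $V_k=\mathrm{Sym}^{2k}\C^2$ is spanned by the powers $\alpha^{2k}$. It carries the invariant symmetric form $Q(\alpha^{2k},\beta^{2k})=\br{\alpha}{\beta}^{2k}$. The maps $\alpha^{2k}\mapsto\iota(N_\alpha)^k$ give the usual decomposition
$$\sln=V_1\oplus\dots\oplus V_{n-1}.$$

\begin{thm}[Menal-Ferrer and Porti \cite{mp1,mp2}]\label{thm:mp}
The character of $\rho_n$ is a smooth point of the character variety, with tangent space $H^1(M;\sln)$ of dimension $h(n-1)$. For any choice of one non-trivial peripheral element in each cusp, the elementary symmetric functions of their eigenvalues are local coordinates.
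\end{thm}

The theorem is stated there for a lift to $SL_n(\C)$, which makes no difference locally. We use the equivalent coordinates $s\in\C^{h(n-1)}$ given by the coefficients of the characteristic polynomials of $A_1,\dots,A_h$. Choose a holomorphic family of representations $\rho^s$ with these coordinates and with $\rho^0=\rho_n$.

The matrix $A_j(0)$ is regular nilpotent, so $A_j(s)$ has a cyclic vector for small $s$. Therefore
\begin{equation}\label{eq:P}
B_j(s)=P_{j,s}(A_j(s))
\end{equation}
for a unique polynomial $P_{j,s}$ of degree less than $n$, depending holomorphically on $s$. The germ $\Ei_n(M)$ determines $P_{j,s}$: use interpolation where the eigenvalues are distinct, and continuity elsewhere. Note that $P_{j,0}(x)=\tau_jx$, where $\tau_j$ is the shape of the $j$--th cusp.

Call a triple of integers $\mathbf{k}=(k_1,k_2,k_3)$ \emph{admissible} if
$$p_{12}=k_1+k_2-k_3,\qquad p_{23}=k_2+k_3-k_1,\qquad p_{31}=k_3+k_1-k_2$$
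are odd and at least $5$. Any three odd integers that are at least $5$ arise in this way. Define an invariant trilinear form $T$ on $V_{k_1}\times V_{k_2}\times V_{k_3}$ by
$$T(\alpha_1^{2k_1},\alpha_2^{2k_2},\alpha_3^{2k_3})=\br{\alpha_1}{\alpha_2}^{p_{12}}\br{\alpha_2}{\alpha_3}^{p_{23}}\br{\alpha_3}{\alpha_1}^{p_{31}}.$$

\begin{lem}\label{lem:bracket}
Let $\mathbf{k}$ be admissible. For all sufficiently large $n$, the form $\tr(X_1[X_2,X_3])$ on $\sln$ restricts on $V_{k_1}\times V_{k_2}\times V_{k_3}$ to a non-zero multiple of $T$.
\end{lem}

\begin{proof}
Write $N_i=N_{\alpha_i}$. The matrix $\exp(x_1N_1)\exp(x_2N_2)\exp(x_3N_3)$ has trace $2+y$, where
$$y=-\sum_{i<j}x_ix_j\br{\alpha_i}{\alpha_j}^2+x_1x_2x_3\br{\alpha_1}{\alpha_2}\br{\alpha_2}{\alpha_3}\br{\alpha_3}{\alpha_1}.$$
Its trace in the $n$--dimensional irreducible representation is $\sum_m\binom{n+m}{2m+1}y^m$. We extract the coefficient of $x_1^{k_1}x_2^{k_2}x_3^{k_3}$.

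A term using the cubic summand of $y$ exactly $d$ times has $d$ odd and $m=(k_1+k_2+k_3-d)/2$. It contributes a non-zero constant times $\binom{n+m}{2m+1}\,T$. The value $d=1$ occurs, and it alone gives the highest power of $n$. Hence
$$\tr\big(\iota(N_1)^{k_1}\iota(N_2)^{k_2}\iota(N_3)^{k_3}\big)=F(n)\,T(\alpha_1^{2k_1},\alpha_2^{2k_2},\alpha_3^{2k_3})$$
for a non-zero polynomial $F$. Interchanging the last two factors changes the sign of the cubic summand, and so changes the sign of this trace. The required multiple is $2F(n)$.
\end{proof}

\section{Eisenstein forms}
\label{sec:forms}

Use the upper half space model $\HH^3=\{(z,t): t>0\}$ with base point $o$ at $z=0$, $t=1$. Let $e=(1,0)$ and $f=(0,1)$ in $\C^2$. Write $u_b\in SL_2(\C)$ for the translation $z\mapsto z+b$, and $a_t=\mathrm{diag}(t^{1/2},t^{-1/2})$. A point $P=u_za_t\,o$ defines the norm
$$\|v\|_P^2=|a_t^{-1}u_z^{-1}v|^2=\big(|v_1-zv_2|^2+t^2|v_2|^2\big)/t$$
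on $\C^2$, and hence a norm on each $V_k$. We measure $V_k$--valued forms with these norms.

There is a vector $e_j$, unique up to sign, with $\mu_j=\pm(1+N_{e_j})$. Put
$$\V_j=\Gamma e_j\subset(\C^2\setminus\{0\})/\pm.$$
This is the horoball packing of the $j$--th cusp, with a meridian direction recorded on each horosphere. By \emph{$j$--th cusp coordinates} we mean a conjugation of $\Gamma$ after which $e_j=e$. The peripheral subgroup then acts as the lattice of translations $\Lambda_j=\Z+\tau_j\Z$, whose covolume we denote by $|\Lambda_j|$.

We use two standard facts about Eisenstein series (see \cite{egm}, Chapters 3 and 6). The series
$$L_{ij}(\sigma)=\sum_{v\in\Lambda_j\backslash\V_i,\ v\ne e_j}|\br{e_j}{v}|^{-2\sigma}$$
converges for $\sigma>2$, and
\begin{equation}\label{eq:residue}
\lim_{\sigma\downarrow2}\,(\sigma-2)L_{jj}(\sigma)=\frac{|\Lambda_j|^2}{\pi\Vol(M)}.
\end{equation}
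In particular, $\V_j$ is closed and discrete. Moreover, the numbers $\br{v}{w}^2$, for distinct $v,w\in\V_j$, form a closed discrete subset of $\C$ not containing $0$.

The group $SL_2(\C)$ acts on $V_k$--valued forms on $\HH^3$ by acting on both the space and the coefficients. The form
$$\omega=(ze+f)^{2k}\,dz$$
is closed and is invariant under all translations. So we may define $\omega_v=g_*\omega$, where $g$ is any matrix with $ge=v$. Applying a diagonal matrix shows that
\begin{equation}\label{eq:scale}
\omega_{cv}=c^{-2k-2}\,\omega_v\qquad(c\in\C\setminus\{0\}).
\end{equation}

Here is a formula for $\omega_v$ at the base point. The map $v\mapsto v^\dagger=(-\bar v_2,\bar v_1)$ commutes with $SU(2)$, sends $e$ to $f$, and satisfies $\br{v^\dagger}{w^\dagger}=\overline{\br{v}{w}}$. There is an isomorphism $\vartheta$ of $SU(2)$--modules from $V_1$ to the complexified cotangent space at $o$ with $\vartheta(f^2)=dz$, since $f^2$ and $dz$ have the same weight. Then
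\begin{equation}\label{eq:point}
\omega_v|_o=|v|^{-4k-4}\,(v^\dagger)^{2k}\otimes\vartheta\big((v^\dagger)^2\big).
\end{equation}
Indeed, this holds for $v=e$, and both sides are $SU(2)$--equivariant and satisfy (\ref{eq:scale}). It follows that the norm of $\omega_v$ at $P$ is a constant times $\|v\|_P^{-2k-2}$.

For $k\ge2$, define
$$E_k^{i}=\sum_{v\in\V_i}\omega_v,\qquad
D_k^{ij}=\sum_{v\in\Lambda_j\backslash\V_i,\ v\ne e_j}\br{e_j}{v}^{-2k-2},\qquad
\eta=\int_\C(u_b)_*\omega_f\;d\mathrm{Area}(b).$$
All three converge absolutely, the first and third locally uniformly with their derivatives. Thus $E_k^i$ is a closed form on $M$ with coefficients in the flat bundle $V_k$, and $\eta$ is a closed, translation invariant form that does not depend on $M$.

\begin{lem}\label{lem:constant}
In $j$--th cusp coordinates,
$$E_k^i=\delta_{ij}\,\omega+|\Lambda_j|^{-1}D_k^{ij}\,\eta+dG,$$
where $G$ is $\Lambda_j$--equivariant, and $G$ and $dG$ are $O(t^{-N})$ for every $N$ as $t\to\infty$. On the cusp torus, $Q(\omega\wedge\omega)=Q(\eta\wedge\eta)=0$ and $\int Q(\eta\wedge\omega)\ne0$.
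\end{lem}

\begin{proof}
Let $R=E_k^i-\delta_{ij}\omega$. Each $v$ contributing to $R$ has the form $c\,u_xf$ with $c=\br{e}{v}\neq 0$. By (\ref{eq:scale}), the average of the translates of $R$ over $\C/\Lambda_j$ is $|\Lambda_j|^{-1}D_k^{ij}\eta$.

Pull $R$ back from $(z,t)$ to $o$ by $u_za_t$. The result is the $\Lambda_j$--periodic function
$$z\longmapsto\sum_v W(a_t^{-1}u_z^{-1}v),$$
where $W(v)$ is the right-hand side of (\ref{eq:point}). Differentiating in $z$ or $\bar z$ amounts to applying a fixed linear vector field to $W$ and multiplying by $t^{-1}$. Since $W$ is homogeneous, the derivatives of order $N$ are bounded, for $t\ge1$, by constant multiples of
$$t^{-N}\sum_v\|v\|_{(z,t)}^{-2k-2}=O\big(t^{-N}\,t^{1-k}L_{ij}(k+1)\big).$$
Hence the closed form $R^\circ$, obtained from $R$ by subtracting its average, is $O(t^{-N})$ for every $N$. Over a bounded set of $z$, our norms differ from a fixed norm on $V_k$ by at most a power of $t$. So we may integrate $R^\circ$ along vertical lines from infinity, and this gives $G$.

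The first two products vanish because $Q$ is symmetric. On the horosphere $t=1$, we have $\omega_f=(-e+wf)^{2k}dw$, where $w=-\bar z/(1+|z|^2)$. Therefore
$$Q(\omega_f\wedge\omega)=(1+wz)^{2k}\,dw\wedge dz=-(1+|z|^2)^{-2k-2}\,d\bar z\wedge dz.$$
The integral of $Q(\eta\wedge\omega)$ over the torus is $|\Lambda_j|$ times the integral of this form over $\C$, which is non-zero.
\end{proof}

For admissible $\mathbf{k}$, define
$$S^j_{\mathbf{k}}=\sum\br{v_1}{v_2}^{-p_{12}-1}\br{v_2}{v_3}^{-p_{23}-1}\br{v_3}{v_1}^{-p_{31}-1},$$
where the sum runs over the $\Gamma$--orbits of ordered triples of distinct elements $v_1,v_2,v_3$ of $\V_j$. The exponents are even, so the signs of the vectors do not matter.

\begin{pro}\label{pro:triple}
The series $S^j_{\mathbf{k}}$ converges absolutely. There is a constant $C_{\mathbf{k}}\ne0$, independent of $M$, such that
$$\int_MT(E^j_{k_1}\wedge E^j_{k_2}\wedge E^j_{k_3})=C_{\mathbf{k}}\,S^j_{\mathbf{k}},$$
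and the integral converges absolutely.
\end{pro}

\begin{proof}
Work in $j$--th cusp coordinates. For $v\ne e$ in $\V_j$, write $v=c(v)\,u_{x(v)}f$, so that
\begin{equation}\label{eq:det}
\br{e}{v}=c(v),\qquad\br{v}{w}=c(v)\,c(w)\,\big(x(v)-x(w)\big).
\end{equation}
Orbits of triples correspond to $\Lambda_j$--orbits of triples $(e,v,w)$. Choose $\delta>0$ with $|\br{v}{w}|\ge\delta$ for all distinct $v,w\in\V_j$. Fix $v$, and let $w\ne v$ run through one $\Lambda_j$--orbit. Since
$$|\br{v}{w}|\ge\max\big(\delta,\ \delta^2|x(v)-x(w)|\big),$$
the sum of $|\br{v}{w}|^{-6}$ is bounded independently of $v$ and of the orbit. All exponents in $S^j_{\mathbf{k}}$ are at most $-6$, so the series is dominated by a constant multiple of $L_{jj}(3)^2$.

Next let $\Theta=T(\omega_{v_1}\wedge\omega_{v_2}\wedge\omega_{v_3})$, where $\omega_{v_i}$ takes values in $V_{k_i}$. In $\bigwedge^3V_1$, the element $\alpha_1^2\wedge\alpha_2^2\wedge\alpha_3^2$ is a fixed non-zero element times $\br{\alpha_1}{\alpha_2}\br{\alpha_2}{\alpha_3}\br{\alpha_3}{\alpha_1}$. So (\ref{eq:point}) and equivariance give, at every point $P$,
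\begin{equation}\label{eq:phase}
\Theta=C\;\overline{\br{v_1}{v_2}}^{\,p_{12}+1}\,\overline{\br{v_2}{v_3}}^{\,p_{23}+1}\,\overline{\br{v_3}{v_1}}^{\,p_{31}+1}\prod_{i=1}^3\|v_i\|_P^{-4k_i-4}\;d\mathrm{vol}
\end{equation}
with $C\ne0$. In particular, $\Theta$ vanishes if two of the $v_i$ coincide.

Otherwise, move the three corresponding ideal points to $\infty$, $0$ and $1$, and put $b_i=2k_i+2$. The density of $\Theta$ becomes a non-zero constant times
$$t^{\,b_1+b_2+b_3-3}\,(|z|^2+t^2)^{-b_2}\,(|z-1|^2+t^2)^{-b_3}.$$
This is integrable, because each $b_i$ is less than the sum of the other two. It is also positive, so $\int_{\HH^3}\Theta\ne0$ and $\int|\Theta|=|\int\Theta|$.

The integral is invariant under $SL_2(\C)$ and has degree $-2k_i-2$ in $v_i$ by (\ref{eq:scale}). Any two triples of pairwise independent vectors differ by a matrix and by rescaling the vectors. Hence
$$\int_{\HH^3}\Theta=C_{\mathbf{k}}\,\br{v_1}{v_2}^{-p_{12}-1}\br{v_2}{v_3}^{-p_{23}-1}\br{v_3}{v_1}^{-p_{31}-1}$$
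with $C_{\mathbf{k}}\neq 0$. Finally, expand the product of the three Eisenstein forms and unfold. The group $\Gamma$ acts freely on triples of distinct elements, and the unfolding is justified by the absolute convergence of $S^j_{\mathbf{k}}$.
\end{proof}

\section{Vanishing of the cup product}
\label{sec:gluing}

Throughout this section, assume that $\Ei_n(M)=\Ei_n(M')$. Objects associated with $M'$ carry a prime.

The polynomials in (\ref{eq:P}) are the same for both manifolds, and in particular $\tau_j=\tau_j'$. Cusp coordinates therefore identify the cusps of $M$ with those of $M'$, together with their flat $\PSL$--bundles. Let $M_Y$ and $M'_Y$ be obtained by removing the regions $t>Y$ from all cusps, where $Y$ is large. Gluing them along their common boundary $\partial$ gives a closed, oriented 3--manifold
$$Z=M_Y\cup_\partial(-M'_Y)$$
with flat bundles $V_k$ and $\sln$.

\begin{lem}\label{lem:unobstructed}
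For $1\le k<n$, the groups $H^1(M;V_k)$ and $H^1(M';V_k)$ have the same image in $H^1(\partial;V_k)$. Moreover, the product
$$[\ ,\ ]\colon H^1(Z;\sln)\times H^1(Z;\sln)\to H^2(Z;\sln)$$
vanishes identically.
\end{lem}

\begin{proof}
In $j$--th cusp coordinates, $A_j(0)=A_j'(0)$. Choose a cyclic vector $w$ for this matrix, and define $g_j(s)$ by
$$g_j(s)\,A_j(s)^iw=A'_j(s)^iw\qquad(0\le i<n).$$
Then $g_j$ is holomorphic and $g_j(0)=1$. It conjugates $A_j(s)$ to $A_j'(s)$, because these have the same characteristic polynomial. By (\ref{eq:P}), it also conjugates $B_j(s)$ to $B_j'(s)$. Differentiating at $s=0$ and using Theorem~\ref{thm:mp} proves the first claim with coefficients $\sln$, and hence with coefficients in each summand $V_k$.

Now glue the flat bundles of $\rho^s$ and $(\rho')^s$ using the maps $g_j(s)\exp C_j$, where $C_j$ is a small element of the centraliser of $A_j(s)$ in $\sln$. This centraliser is spanned by the trace-free parts of the powers of $A_j(s)$, so we obtain a holomorphic family of flat bundles on $Z$ with $2h(n-1)$ parameters.

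Every class $\xi\in H^1(Z;\sln)$ is tangent to this family. Indeed, its restrictions to $M$ and $M'$ are tangent to $\rho^s$ and $(\rho')^s$ in certain directions $\dot s$ and $\dot s'$. Both directions can be read off from the restriction of $\xi$ to $\partial$, so they are equal. After subtracting the corresponding tangent vector of the family, $\xi$ vanishes on both halves. By the Mayer--Vietoris sequence, it then comes from $H^0(\partial;\sln)$. Such classes are the tangent vectors obtained by varying the $C_j$ at $s=0$.

A class tangent to an arc of representations satisfies $[\xi,\xi]=0$, this being the obstruction to a deformation of second order \cite{go}. The product is symmetric on $H^1$, so it vanishes by polarisation.
\end{proof}

\begin{pro}\label{pro:sums}
For $2\le k<n$ and all $i,j$, we have $D_k^{ij}=(D_k^{ij})'$. If $\mathbf{k}$ is admissible and $n$ is large enough for Lemma~\ref{lem:bracket} to hold, then $S^j_{\mathbf{k}}=(S^j_{\mathbf{k}})'$ for all $j$.
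\end{pro}

\begin{proof}
By Lemma~\ref{lem:constant}, the class of $E_k^i-(E_k^i)'$ on the $j$--th boundary torus is $\epsilon_j[\eta]$, where
$$\epsilon_j=|\Lambda_j|^{-1}\big(D_k^{ij}-(D_k^{ij})'\big).$$
By Lemma~\ref{lem:unobstructed}, this class on $\partial$ lies in the image of $H^1(M;V_k)$. That image is isotropic for the pairing $\int_\partial Q(\cdot\wedge\cdot)$, by Stokes' theorem. Pairing with $E_k^j$ gives $\epsilon_j\int Q(\eta\wedge\omega)=0$, so $\epsilon_j=0$.

Fix $j$, and write $E_k=E_k^j$. In every cusp, we now have $E_k-E_k'=dG_k$, where $G_k$ and $dG_k$ decay faster than any power of $t$. Let $\chi(t)=\chi_0(t-Y)$, where $\chi_0$ is a fixed smooth function equal to $0$ on $(-\infty,-2]$ and to $1$ on $[-1,\infty)$. The closed form
$$\widetilde{E}_k=E_k'+d(\chi G_k)$$
on $M'_Y$ agrees with $E_k$ near $\partial$. So the pair $(E_k,\widetilde{E}_k)$ represents a class $\xi_k\in H^1(Z;V_k)$.

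Lemma~\ref{lem:unobstructed} gives $\int_Z\tr(\xi_{k_1}\wedge[\xi_{k_2},\xi_{k_3}])=0$. By Lemma~\ref{lem:bracket}, this says that
$$\int_{M_Y}T(E_{k_1}\wedge E_{k_2}\wedge E_{k_3})=\int_{M'_Y}T(\widetilde{E}_{k_1}\wedge\widetilde{E}_{k_2}\wedge\widetilde{E}_{k_3}).$$
The forms $\widetilde{E}_k$ and $E_k'$ differ only where $Y-2\le t\le Y$. There the difference is smaller than any power of $1/Y$, while $E_k'$ is bounded by a power of $Y$. Letting $Y\to\infty$ and applying Proposition~\ref{pro:triple} gives $C_{\mathbf{k}}S^j_{\mathbf{k}}=C_{\mathbf{k}}(S^j_{\mathbf{k}})'$.
\end{proof}

\section{Recognising a horoball packing}
\label{sec:packings}

We need two further tools. The first recovers the terms of a series from its values.

\begin{lem}\label{lem:moments}
Let $\Sigma\subset\C\setminus\{0\}$ be a bounded set with no accumulation point other than $0$. Suppose that $F\colon\Sigma^d\to\C$ satisfies $\sum_y|F(y)|\,|y_1\cdots y_d|^3<\infty$, and that
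$$\sum_yF(y)\,y_1^{m_1}\cdots y_d^{m_d}=0\qquad\text{for all }m_1,\dots,m_d\ge3.$$
Then $F=0$.
\end{lem}

\begin{proof}
For $d=1$, the function $\sum_yF(y)\,y^3/(1-yz)$ is meromorphic on $\C$ and has zero Taylor series at the origin. So its residue at each point $1/y$ vanishes, whence $F(y)=0$.

In general, fix $m_2,\dots,m_d$ and group the terms according to $y_1$. The case $d=1$ shows that each group has sum zero. Now use induction on $d$.
\end{proof}

The second tool rests on Ratner's orbit closure theorem \cite{ra}. Let $\Delta$ be a lattice in a connected Lie group $H$, and let $U\le H$ be generated by unipotent one-parameter subgroups. The theorem states that the closure of $\Delta U$ in $\Delta\backslash H$ is the orbit $\Delta L$ of a closed connected subgroup $L\supseteq U$ in which $L\cap\Delta$ is a lattice.

\begin{lem}\label{lem:ratner}
Let $\Gamma_0,\dots,\Gamma_m$ be lattices in $G=\PSL$. For $1\le l\le m$, let $\W_l$ be a closed, countable, $\Gamma_l$--invariant subset of $(\C^2\setminus\{0\})/\pm$. If
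$$\Gamma_0e\subset\W_1\cup\dots\cup\W_m,$$
then $\Gamma_0$ is commensurable with some $\Gamma_l$, $l\ge1$.
\end{lem}

\begin{proof}
Apply Ratner's theorem to $H=G^{m+1}$, $\Delta=\Gamma_0\times\dots\times\Gamma_m$ and the diagonal subgroup $U$. The Lie algebra of $L$ is invariant under the diagonal copy of $\mathfrak{sl}_2(\C)$. It therefore has the form $\mathfrak{sl}_2(\C)\otimes_\C W$ for a complex subspace $W\subset\C^{m+1}$. Since it is a subalgebra containing the diagonal, $W$ contains $(1,\dots,1)$ and is closed under coordinatewise multiplication. So $L$ is a product of diagonal subgroups, indexed by the blocks of a partition of $\{0,\dots,m\}$.

As $L\cap\Delta$ is a lattice in $L$, the groups $\Gamma_l$ in any one block intersect in a lattice, and so they are commensurable. It remains to show that $\{0\}$ is not a block.

Suppose that it is. Choose $g\in G$ with $ge\notin\W_1\cup\dots\cup\W_m$. Then $(1,g,\dots,g)\in L$. Hence there are $\gamma_i\in\Gamma_0$ with $\Gamma_l\gamma_i\to\Gamma_lg$ for all $l\ge1$. Since $\W_l$ is closed and $\Gamma_l$--invariant, $\gamma_ie\notin\W_l$ for all $l\geq 1$ once $i$ is large. This contradicts the hypothesis.
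\end{proof}

\section{Proofs of the main results}
\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $j$ and put both groups in $j$--th cusp coordinates. Write $\V=\V_j$, $\V'=\V'_j$ and $\Lambda=\Lambda_j=\Lambda_j'$. The germs agree in arbitrarily large rank. So Proposition~\ref{pro:sums} gives $D_k^{jj}=(D_k^{jj})'$ for all $k\ge2$, and $S^j_{\mathbf{k}}=(S^j_{\mathbf{k}})'$ for all admissible $\mathbf{k}$.

Let $\Sigma$ be the set of numbers $\br{v}{w}^{-2}$, where $v$ and $w$ are distinct and lie both in $\V$ or both in $\V'$. Apply Lemma~\ref{lem:moments} with $d=1$ to the difference of the counting functions for $M$ and $M'$. It shows that the numbers $\br{e}{v}^2$, for $v\neq e$ in $\Lambda\backslash\V$, agree with the corresponding numbers for $\V'$, with multiplicities. Hence $L_{jj}=L_{jj}'$, and $\Vol(M)=\Vol(M')$ by (\ref{eq:residue}).

The same lemma with $d=3$ shows that the triples of numbers
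\begin{equation}\label{eq:triples}
\big(\br{e}{v}^2,\ \br{v}{w}^2,\ \br{w}{e}^2\big),
\end{equation}
for distinct $v,w\ne e$, are the same for $\V$ and for $\V'$.

Use the notation of (\ref{eq:det}). Fix $w\in\V\setminus\{e\}$ and put $b=x(w)$. The elements $w'\in\V'$ with $c(w')^2=c(w)^2$ form a finite, non-zero number of $\Lambda$--orbits. Choose representatives $w_1',\dots,w_m'$, and put $b_l=x(w_l')$.

Let $v\in\V\setminus\{e,w\}$. There are $v'\in\V'$ and an index $l$ such that $(e,v',w_l')$ has the same invariants (\ref{eq:triples}) as $(e,v,w)$. By (\ref{eq:det}),
$$c(v')=\pm c(v)\qquad\text{and}\qquad x(v')-b_l=\pm\big(x(v)-b\big).$$
The matrix $\varsigma=\mathrm{diag}(-1,1)$ preserves $c$, changes the sign of $x$, and acts on $\HH^3$ as the rotation $z\mapsto-z$. We conclude that
$$u_{-b}\V\ \subset\ \bigcup_{l=1}^m\big(u_{-b_l}\V'\ \cup\ \varsigma u_{-b_l}\V'\big),$$
since the images of the two remaining vectors $e$ and $w$ clearly lie in the right-hand side.

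The left-hand side is the orbit of $e$ under $u_{-b}\Gamma u_b$. Each set on the right is closed, countable and invariant under the corresponding conjugate of $\Gamma'$. By Lemma~\ref{lem:ratner}, $\Gamma$ is commensurable with $\phi_j\Gamma'\phi_j^{-1}$, where $\phi_j$ is the isometry defined by $u_bu_{-b_l}$ or $u_b\varsigma u_{-b_l}$ for some $l$. This isometry has the form $z\mapsto\pm z+\text{constant}$, so it conjugates the markings as claimed.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
By the theorem of J{\o}rgensen and Thurston \cite{th}, only finitely many hyperbolic 3--manifolds have volume $\Vol(M)$. This gives the first statement.

For the second, use Theorem~\ref{thm:main} to conjugate $\Gamma'$ so that it is commensurable with $\Gamma$ and $\mu'=\mu^{\pm1}$. Then $\Gamma'$ lies in the commensurator of $\Gamma$, and so it normalises $\Gamma$. Thus $\Gamma\cap\Gamma'$ is a normal subgroup of $\Gamma'$ containing the meridian $\mu'$. A knot group is normally generated by a meridian, so $\Gamma'\subset\Gamma$. The covolumes agree, and hence $\Gamma'=\Gamma$.

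The resulting isometry $M'\to M$ preserves orientation and takes meridian to meridian. It therefore gives an orientation preserving homeomorphism of $S^3$ taking $K'$ to $K$.
\end{proof}

\end{document}
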